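\documentclass[twoside,a4paper,11pt]{article}
\usepackage{amsfonts, amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=30mm]{geometry}

\numberwithin{equation}{section}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{On classical images of triangle groups:\\ a converse to Scott's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} The support of a matrix is the codimension of its largest eigenspace. Let $\eps>0$ and let $S$ be a finite quasisimple classical group of dimension $n\geq N(\eps)$. We prove that if $S$ has elements of orders $a$, $b$, $c$ whose supports sum to at least $(2+\eps)n$, then $S$ is generated by three elements of orders $a$, $b$, $c$ with product $1$. The bound $N(\eps)$ depends neither on the triple nor on the field, and by Scott's inequality the constant $2$ cannot be lowered. Under a mild further condition the geometric conjugacy classes can be prescribed, and almost every triple with product $1$ in these classes generates $S$.

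\section{Introduction}\label{s:intro}

A finite group is \emph{$(a,b,c)$-generated} if it is an image of the triangle group
$$T_{a,b,c}=\langle x,y,z: x^a=y^b=z^c=xyz=1\rangle.$$
Every finite simple group has a generating pair, so it is $(a,b,c)$-generated for some triple, and the basic problem of the subject is to say for which. For nonabelian simple groups other than ${\rm Alt}_5$, only the \emph{hyperbolic} triples, those with $1/a+1/b+1/c<1$, can occur.\\

Most of what is known concerns a fixed hyperbolic triple. All large alternating groups are then $(a,b,c)$-generated \cite{Everitt,LSalt}. For groups of a fixed Lie type, Marion \cite{Marion} proposed a dimension count that separates reducible, rigid and nonrigid triples. His conjecture that a rigid triple has finitely many images in each characteristic was proved for simple groups by Jambor, Litterick and Marion \cite{JLM}, building on \cite{LLM1}, and in general by Litterick and Martin \cite{LM}. Most nonrigid triples have many images \cite{LLM1,LLM2}. These methods take the field to be large in terms of the rank.

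In large rank over an arbitrary field, explicit constructions show that ${\rm SL}_n(q)$ with $n\geq 287$, and several other classical families, are $(2,3,7)$-generated \cite{LTW,LuT}. Liebeck and Shalev \cite{LSfuchs} conjectured that a random homomorphism from a fixed Fuchsian group to a simple classical group of large rank is onto. Liebeck, Shalev and Tiep \cite{LST} proved cases of this over large fields, for Fuchsian groups of sufficiently large measure.\\

In this paper the triple is not fixed. It may depend on the group in any way, as it must if one starts from the group and asks which triples occur. Let $S$ be one of ${\rm SL}_n(q)$, ${\rm SU}_n(q)$, ${\rm Sp}_n(q)$, $\Omega^{\pm}_n(q)$ ($n$ even) or $\Omega_n(q)$ ($nq$ odd). We call $S$ a \emph{classical group of dimension $n$}. Let $V$ be its natural module and $K$ an algebraic closure of $\F_q$. For $g\in S$ let $m(g)$ be the largest dimension of an eigenspace of $g$ on $V\otimes K$. The \emph{support} of $g$ is $\nu(g)=n-m(g)$.

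The standard obstruction to generation is Scott's inequality \cite{Scott}: if $x_1,x_2,x_3$ generate $S$ and $x_1x_2x_3=1$, then the codimensions of their fixed spaces sum to at least $2n$. Our main result is an asymptotic converse.

\begin{theorem}\label{t:orders}
For every $\eps>0$ there is an integer $N(\eps)$ with the following property. Let $S$ be a classical group of dimension $n\geq N(\eps)$ over any finite field. Suppose that $g_1,g_2,g_3\in S$ have orders $a,b,c$ and that
\begin{equation}\label{e:scott}
\nu(g_1)+\nu(g_2)+\nu(g_3)\geq (2+\eps)n.
\end{equation}
Then $S$ is generated by elements $x_1,x_2,x_3$ of orders exactly $a,b,c$ with $x_1x_2x_3=1$.
\end{theorem}

We deduce this from a statement about conjugacy classes. For $g\in S$ let $C(g)$ be the set of elements of $S$ that are conjugate to $g$ in the algebraic group ${\rm SL}_n(K)$, ${\rm Sp}_n(K)$ or ${\rm SO}_n(K)$. For a prime $r$, we say that $g$ is \emph{$r$-cyclic} if $V\otimes K$ is a direct sum of $r$ subspaces that $g$ permutes cyclically.

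\begin{theorem}\label{t:classes}
Let $0<\eps\leq 1$, let $n$ be sufficiently large in terms of $\eps$, and let $S$ be a classical group of dimension $n$ over any finite field. Suppose that $g_1,g_2,g_3\in S$ satisfy {\rm (\ref{e:scott})} and the following condition.
\begin{enumerate}
\item[$(*)$] For each prime $r$, either at most one $g_i$ is $r$-cyclic, or every $r$-cyclic $g_i$ has $m(g_i)\leq \eps n/10$.
\end{enumerate}
Then $C(g_1)\times C(g_2)\times C(g_3)$ contains triples with product $1$, and the proportion of these that generate $S$ is at least $1-q^{-\eps n/20}$.
\end{theorem}

An $r$-cyclic element has trace $0$ and order divisible by $r$. So $(*)$ holds whenever two of the $g_i$ have nonzero trace, and whenever the three orders are pairwise coprime. The elements need not be semisimple, and the characteristic is arbitrary.

We give two consequences of Theorem \ref{t:orders}. The first locates the threshold for a family of triples, and shows that the constant $2$ in (\ref{e:scott}) is best possible.

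\begin{corollary}\label{c:threshold}
Let $r\geq 5$ be a prime not dividing $q$, let $k$ be the order of $q$ modulo $r$, and let $f$ be the remainder of $n$ on division by $k$. If $f>n/3$, then ${\rm SL}_n(q)$ is not $(r,r,r)$-generated. If $f\leq (1/3-\eps)n$ and $n$ is large in terms of $\eps$ alone, then it is.
\end{corollary}

\begin{corollary}\label{c:linear}
There is an absolute constant $A_0$ such that, for every hyperbolic triple $a\leq b\leq c$, every classical group of dimension at least $A_0c$ is $(a,b,c)$-generated.
\end{corollary}

The linear dependence on $c$ cannot be improved: if $c$ is prime and $q$ is a primitive root modulo $c$, then ${\rm SL}_n(q)$ has no element of order $c$ for $n<c-1$.\\

The proof of Theorem \ref{t:classes} counts triples by the Frobenius formula, in $S$ and in its maximal subgroups. For the count in $S$ we show that the mean of an irreducible character $\chi$ over $C(g)$ is at most $\chi(1)^{m(g)/n+o(1)}$ in absolute value. Exponents of this kind were found in \cite{BLST,TT} for elements whose centralizer lies in a proper Levi subgroup, in good characteristic and with a factor depending on the rank. Larsen and Tiep \cite{LT} treat all elements, with exponent $1-\sigma\nu(g)/n$ for a small constant $\sigma$, which is too weak for three classes. Our estimate rests on Lusztig's families, the Springer correspondence and a theorem of Geck \cite{Geck1}. For characters of small degree we amplify by tensor powers, an idea of Guralnick, Larsen and Tiep \cite{GLT1,GLT2}.

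The main difficulty is generation. Near Scott's bound there may be only about $q^{\eps n^2/2}$ conjugacy classes of triples, so a large subgroup cannot be discarded because of its order. We therefore state the character estimate in terms of vectors in a Euclidean space. In this form it passes to direct products, wreath products, tensor products and changes of field, and a single convexity inequality then handles all these subgroups.

The method does not cover the outer cosets of the subgroups in the last row of Table \ref{ta:large}, and this is the only reason for condition $(*)$. We do not know whether $(*)$ can be dropped, and we have not computed $N(\eps)$. The classification of finite simple groups enters through \cite{Liebeck,GLT0}.\\

The paper is arranged as follows. In \S\ref{s:pre} we collect preliminary results and reduce Theorem \ref{t:orders} and the corollaries to Theorem \ref{t:classes}. In \S\ref{s:sub} we prove Theorem \ref{t:classes} assuming a bound for character sums, Theorem \ref{t:control}. That bound is proved in \S\ref{s:char}.

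\section{Supports and Jordan forms}\label{s:pre}

We fix $\eps\in(0,1]$ and take $n$ large in terms of $\eps$. Constants implied by $O(\cdot)$ depend at most on $\eps$. We write $x\lesssim y$ for $x\leq q^{O(n\log n)}y$, and $x\approx y$ for $x\lesssim y\lesssim x$.

Let $\F$ be the field over which $V$ is defined, so $\F=\F_{q^2}$ in the unitary case and $\F=\F_q$ otherwise. In the linear case all subspaces count as totally singular. Let $I=I(V)$ be ${\rm GL}_n(q)$, ${\rm GU}_n(q)$, ${\rm Sp}_n(q)$ or ${\rm SO}(V)$, where ${\rm SO}$ denotes the connected group, so that ${\rm SO}(V)=\Omega(V)$ for $q$ even. Let $\Delta=\Delta(V)=G^F$ be the corresponding group with connected centre. Here $F$ is a Frobenius endomorphism, and $G$ is ${\rm GL}_n(K)$, ${\rm CSp}_n(K)$, ${\rm CSO}_n(K)$ ($n$ even) or ${\rm SO}_n(K)$ ($n$ odd). Then $S\leq I$ are normal subgroups of $\Delta$ of index $O(q)$. A \emph{geometric class} of $\Delta$ is a nonempty intersection of $\Delta$ with a conjugacy class of $G$. Set $e=1$ in the linear and unitary cases and $e=1/2$ otherwise, and put
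$$\beta=\beta(V)=q^e.$$

For a matrix $x$ over $K$, let $d_{\lambda,j}(x)$ be the number of its Jordan blocks with eigenvalue $\lambda$ and size at least $j$. Let $d(x)$ be the vector of all these numbers, and $\|d(x)\|$ its Euclidean norm. The entries of $d(x)$ sum to the dimension, and the largest one is $m(x)$. Hence $\|d(x)\|^2\leq n\,m(x)$ for $x\in\Delta$.

\begin{lem}\label{l:standard}
The following assertions hold.
\begin{enumerate}[(i)]
\item $|\Delta|\approx\beta^{n^2}$, and $|C_\Delta(x)|\approx\beta^{\|d(x)\|^2}$ for $x\in\Delta$.
\item A finite reductive group over $\F_q$ of rank $O(n)$ has $\lesssim 1$ conjugacy classes.
\item If $x-y$ has rank $k$, then each entry of $d(x)-d(y)$ is at most $k$ in absolute value.
\item If $x$ permutes cyclically the summands of $V_1\oplus\dots\oplus V_\ell$, then the nonzero entries of $d(x)$ are those of $d(x^\ell|_{V_1})$, each repeated $\ell$ times.
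\end{enumerate}
\end{lem}

\begin{proof}
In every characteristic $C_G(x)$ has dimension $e\|d(x)\|^2+O(n)$ and $2^{O(n)}$ components \cite[Chapters 3 and 4]{LiebeckSeitz}, which gives (i). For (ii) see \cite{FG}. Part (iii) follows from the interlacing of invariant factors under a perturbation of rank one \cite{Thompson}. For (iv), a summand $K[X]/(X-\lambda)^k$ for $x^\ell|_{V_1}$ gives a summand $K[X]/(X^\ell-\lambda)^k$ for $x$.
\end{proof}

By (i) and (ii), both $C(g)$ and the geometric class of $g$ have size $\approx\beta^{n^2-\|d(g)\|^2}$. Let $\tau$ be the permutation character of $S$ on the vectors of $V$.

\begin{lem}\label{l:level}
The following assertions hold.
\begin{enumerate}[(i)]
\item For fixed $\sigma>0$ we have $\sum_{\chi\in\Irr(S)}\chi(1)^{-\sigma}\to 1$ as $n\to\infty$, uniformly in $q$.
\item Let $\chi\in\Irr(S)$ be nontrivial, with $\chi(1)=q^{nL}$. Then $L\geq 1/3$, and $\chi\overline{\chi}$ is a subcharacter of $\tau^k$ for some $k=O(L)$.
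\item $\langle\tau^k,1\rangle\leq q^{O(k^2)}$ for all $k\geq 1$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is \cite[Theorem 1.2]{LSzeta}. By \cite[\S1]{GLT1} and \cite[Theorem 1.5, Lemma 3.4]{GLT2}, we have $L\geq 1/3$ and $\chi$ has level $\ell=O(L)$. By the definition of level, $\chi$ is a constituent of a product of $\ell$ reducible Weil characters $\omega$, each with $\omega\overline{\omega}\in\{\tau,\tau^2\}$. As $\tau$ contains the trivial character, (ii) holds with $k=2\ell$. By Witt's lemma, an orbit of the isometry group on $V^k$ is determined by the linear relations among the vectors and the values of the form on them. Since $S$ has index $O(q)$ in that group, (iii) follows.
\end{proof}

The next notion will carry all our dimension counts.

\begin{defn}
Let $d=(d_i)$ be a finitely supported vector of nonnegative reals. A pair $(A,B)$ is \emph{admissible for $d$} if there are vectors $v_i$ in a Euclidean space with
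$$\|v_i\|\leq d_i,\qquad \sum_i\|v_i\|^2\leq A,\qquad \Big\|\sum_iv_i\Big\|^2\geq B.$$
\end{defn}

Admissibility does not depend on how the entries of $d$ are labelled. Recall that $d'$ \emph{majorizes} $d$ if $d=Dd'$ for a doubly stochastic matrix $D$. For partitions this is the dominance order.

\begin{lem}\label{l:convex}
Let $d$ have sum $n$ and largest entry $m$, and let $(A,B)$ be admissible for $d$.
\begin{enumerate}[(i)]
\item $\|d\|^2-A\leq \frac mn(n^2-B)$.
\item If $(A',B')$ is admissible for $d'$, then $(A+A',B+B')$ is admissible for $d+d'$.
\item The admissible pairs for $d$ form a convex set containing $(0,0)$ and $(\|d\|^2,n^2)$.
\item $(A,\ell B)$ is admissible for the vector obtained by repeating each entry of $d$ exactly $\ell$ times.
\item $(A,B)$ is admissible for every vector that $d$ majorizes.
\end{enumerate}
\end{lem}

\begin{proof}
We may discard zero entries. The numbers $d_i-\|v_i\|^2/d_i$ are nonnegative, so
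$$\sum_i(d_i^2-\|v_i\|^2)\leq m\sum_i\Big(d_i-\frac{\|v_i\|^2}{d_i}\Big)\leq m\Big(n-\frac{1}{n}\Big\|\sum_iv_i\Big\|^2\Big),$$
the last step by the Cauchy--Schwarz inequality. This is (i). For (ii) use the vectors $v_i\oplus v_i'$. For (iii) use $\sqrt{\kappa}\,v_i\oplus\sqrt{1-\kappa}\,v_i'$ with $0\leq\kappa\leq1$, and the systems $v_i=0$ and $v_i=d_i\in\mathbb{R}$. For (iv) use $\ell$ copies of each $v_i/\sqrt{\ell}$. For (v) use the vectors $\sum_jD_{ij}v_j$.
\end{proof}

We now show that condition $(*)$ can always be arranged if only the orders are prescribed.

\begin{lem}\label{l:modify}
Let $g\in S$ be $r$-cyclic for some prime $r$, with $m(g)>\eps n/20$. Then there is $g'\in S$ of the same order as $g$, with $m(g')=m(g)+O(n^{2/3})$, that is not $r'$-cyclic for any prime $r'$.
\end{lem}

\begin{proof}
By Lemma \ref{l:standard}(iv) the value $m(g)$ occurs at least twice in $d(g)$. So $d_{\lambda,j}(g)>\eps n/20$ for some $(\lambda,j)\neq(1,1)$. Then $\lambda$ has degree at most $20/\eps$ over $\F$, and $g$ has at least $\eps n/40$ nontrivial Jordan blocks with eigenvalue $\lambda$ and size at most $40/\eps$.

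Write $V$ as an orthogonal direct sum of orthogonally indecomposable $g$-invariant subspaces. On each summand the Jordan blocks have a single size, there are at most two for each eigenvalue, and the eigenvalues are conjugate over $\F_q$ up to inversion \cite{Wall,LiebeckSeitz}. So a number of summands linear in $n$ have eigenvalue $\lambda$, dimension $O(1)$ and nontrivial action of $g$. For a summand $Y_l$, let $h_l$ be the isometry equal to $g$ on $Y_l$ and to $1$ on the other summands. The quotient of the isometry group by $S$ is abelian, and it is either detected by the determinant or of order at most $4$. We can therefore choose more than $2n^{2/3}$ such summands $Y_1,Y_2,\dots$ for which the $h_l$ have the same Jordan form and the same image in this quotient.

For $n^{2/3}\leq k\leq 2n^{2/3}$ put $g^{(k)}=g(h_1\cdots h_{k-1})^{-1}h_k^{k-1}$. This element lies in $S$. It acts as a power of $g$ on every summand and as $g$ outside $Y_1,\dots,Y_k$. Since it acts as $g$ on $Y_{k+1}$, it has the same order as $g$. Entry by entry,
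$$d(g^{(k)})=d(g)+k\big(d(1_{Y_1})-d(g|_{Y_1})\big)+O(1).$$
The coefficient of $k$ is positive at $(1,1)$ and nonpositive elsewhere. Hence any other entry equals the $(1,1)$ entry for only $O(1)$ values of $k$, and only if it is at least $n^{2/3}-O(1)$ in $d(g)$. There are $O(n^{1/3})$ such entries. So for some $k$ the positive value $d_{1,1}(g^{(k)})$ occurs just once in $d(g^{(k)})$. By Lemma \ref{l:standard}(iv) we may take $g'=g^{(k)}$.
\end{proof}

\begin{prop}\label{p:reduction}
Theorem \ref{t:orders} and Corollaries \ref{c:threshold} and \ref{c:linear} follow from Theorem \ref{t:classes}.
\end{prop}

\begin{proof}
In Theorem \ref{t:orders}, replace by $g_i'$ each $g_i$ to which Lemma \ref{l:modify} applies. The new triple satisfies (\ref{e:scott}) and $(*)$ with $\eps/2$ in place of $\eps$, so Theorem \ref{t:classes} applies.

In Corollary \ref{c:threshold}, an element of order dividing $r$ has a fixed space of dimension at least $f$, so the first claim follows from Scott's inequality. For the second, the cyclic group of order $r$ has $(r-1)/k$ nontrivial irreducible modules over $\F_q$, all of dimension $k$. Take $\lfloor n/k\rfloor$ of them, distributed as evenly as possible, and $f$ trivial modules. If $k>1$ a generator acts with determinant $1$; if $k=1$ we change one diagonal entry to achieve this. The resulting element $g$ has order $r$ and $m(g)\leq\max(f,n/4)+2$. Apply Theorem \ref{t:orders} to $(g,g,g)$.

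For Corollary \ref{c:linear}, note that $S$ contains ${\rm Alt}_k$ with $k=\lfloor n/2\rfloor-1$, acting on $V$ by two copies of the permutation module and at most three trivial modules. For $u\in\{a,b,c\}$ take a product $g_u$ of an even number of disjoint $u$-cycles with fewer than $2u$ fixed points. Then $m(g_u)\leq n/u+4u+3$. A hyperbolic triple has $1/a+1/b+1/c\leq 41/42$ and $c\geq 4$. So (\ref{e:scott}) holds with $\eps=1/84$ once $n\geq 1260c$.
\end{proof}

\section{Triples in maximal subgroups}\label{s:sub}

For a character $\theta$ and a subset $X$ of a finite group, we write $\theta[X]$ for the sum of $\theta$ over $X$ and $\theta(X)$ for its mean. If $D_1,D_2,D_3$ are unions of conjugacy classes of a finite group $M$, then by the Frobenius formula the number of triples in $D_1\times D_2\times D_3$ with product $1$ is
\begin{equation}\label{e:frob}
\frac1{|M|}\sum_{\theta\in\Irr(M)}\frac{\theta[D_1]\,\theta[D_2]\,\theta[D_3]}{\theta(1)}.
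\end{equation}
Like the symbol $\lesssim$, the next definition refers to a family of groups, with uniform implied constants.

\begin{defn}
A finite group $M$ acting linearly on $V$, not necessarily faithfully, is \emph{controlled} if $|\Irr(M)|\lesssim1$ and $M$ has a partition into $\lesssim1$ parts $X$ with the following properties. The vector $d(x)$ takes a constant value $d(X)$ on $X$, and for each $\theta\in\Irr(M)$ there is a pair $(A,B)$, admissible for $d(X)$, with
$$|\theta[X]|\lesssim|M|\,\beta^{-A}\qquad\textrm{and}\qquad\theta(1)\gtrsim|M|\,\beta^{-B}.$$
\end{defn}

Let $m(X)$ be the largest entry of $d(X)$. For a controlled group, Lemma \ref{l:convex}(i) gives
\begin{equation}\label{e:control}
|\theta[X]|\lesssim|M|\,\beta^{-\|d(X)\|^2}\Big(\frac{\theta(1)|S|}{|M|}\Big)^{m(X)/n}.
\end{equation}

\begin{thm}\label{t:control}
The group $\Delta(V)$ is controlled, with the geometric classes as parts.
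\end{thm}

We postpone the proof to \S\ref{s:char}. This section establishes the following.

\begin{prop}\label{p:provided}
Theorem \ref{t:classes} follows from Theorem \ref{t:control}.
\end{prop}

We assume Theorem \ref{t:control} for the rest of the section, and begin with the count in $S$.

\begin{lem}\label{l:bound}
Let $g\in S$, $C=C(g)$ and $m=m(g)$.
\begin{enumerate}[(i)]
\item $|\chi(C)|\lesssim\chi(1)^{m/n}$ for every irreducible character $\chi$ of $I$ or of $S$.
\item $|\chi(C)|\leq\chi(1)^{m/n+\eps/6}$ for every $\chi\in\Irr(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $X\subseteq I$ be the geometric class of $g$. By (\ref{e:control}), $|\chi(X)|/\chi(1)\lesssim\chi(1)^{m/n-1}$ for $\chi\in\Irr(\Delta)$. Since $X$ is $\Delta$-invariant, Clifford's theorem shows that an irreducible constituent of $\chi|_I$ has the same ratio $\chi(X)/\chi(1)$, and its degree is no larger. So the bound holds for $I$.

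We have $C=X$ unless $S$ is orthogonal and $q$ is odd. In that case $2\chi[C]=\chi[X]+(\chi\sigma)[X]$, where $\sigma$ is the linear character of $I$ with kernel $S$, and $|C|\approx|X|$. This proves (i) for $I$. As $C$ is $I$-invariant, Clifford's theorem gives it for $S$.

For (ii) let $\chi$ be nontrivial, with $\chi(1)=q^{nL}$. If $L\geq n^{1/4}$, then (i) suffices. Otherwise put $k=\lceil n^{1/4}\rceil$. By Lemma \ref{l:level}, the character $(\chi\overline\chi)^k$ has at most $q^{O(k^2L^2)}$ irreducible constituents, counted with multiplicity. Each has degree at most $\chi(1)^{2k}$. By Jensen's inequality and (i),
$$|\chi(C)|^{2k}\leq(\chi\overline\chi)^k(C)\leq q^{O(k^2L^2+n\log n)}\chi(1)^{2km/n}.$$
Take $2k$-th roots. Since $1/3\leq L<n^{1/4}$, we have $kL^2+(n\log n)/k=o(nL)$, and (ii) follows.
\end{proof}

Now let $g_1,g_2,g_3$ be as in Theorem \ref{t:classes}. Put $C_i=C(g_i)$, $d_i=d(g_i)$ and $m_i=m(g_i)$, so that
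\begin{equation}\label{e:slack}
m_1+m_2+m_3\leq(1-\eps)n,\qquad\sum_i\|d_i\|^2\leq(1-\eps)n^2.
\end{equation}
Let $\cT$ be the set of triples in $C_1\times C_2\times C_3$ with product $1$. By Lemma \ref{l:bound}(ii) we have $|\chi(C_1)\chi(C_2)\chi(C_3)|/\chi(1)\leq\chi(1)^{-\eps/2}$. So (\ref{e:frob}) and Lemma \ref{l:level}(i) give
\begin{equation}\label{e:count}
|\cT|=(1+o(1))\frac{|C_1||C_2||C_3|}{|S|}\approx\beta^{2n^2-\sum_i\|d_i\|^2}.
\end{equation}
In particular $\cT$ is nonempty. For $M\leq S$, let $\Pr(M)$ be the proportion of triples in $\cT$ that lie in a conjugate of $M$. An induced character satisfies $\theta^S[C_i]=|S:M|\,\theta[C_i\cap M]$. Hence (\ref{e:frob}) and (\ref{e:count}) give
\begin{equation}\label{e:induced}
\Pr(M)\leq2\sum_{\theta\in\Irr(M)}\frac{|\theta^S(C_1)\,\theta^S(C_2)\,\theta^S(C_3)|}{\theta^S(1)}.
\end{equation}

We first treat the subgroups of small index.

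\begin{lem}\label{l:small}
There is $\delta\in(0,1/10)$, depending only on $\eps$, with the following property. Let $1\leq j\leq\delta n$. Let $M$ be the stabilizer in $S$ of a totally singular or nondegenerate $j$-space, or of a subspace of codimension $j$ in the linear case. For $q$ even and $j=1$ we also allow the stabilizer of a nonsingular $1$-space, and ${\rm O}^\pm_n(q)<{\rm Sp}_n(q)$. Then $\Pr(M)\leq4q^{-\eps nj/16}$.
\end{lem}

\begin{proof}
We have $q^{nj/2}\leq|S:M|\leq q^{2nj}$. Let $\pi=1_M^S$. For a subspace stabilizer, $\pi$ is a subcharacter of $\tau^j$. For ${\rm O}_n^\pm(q)$ we have $\pi\leq\tau$ pointwise, because an element $x$ fixes either none or exactly $\tau(x)$ of the quadratic forms with the given polarization. For $\chi\in\Irr(S)$ with $\chi(1)=q^{nL}$, put $\kappa(\chi)=\langle\chi\pi,\chi\pi\rangle$. In both cases $\kappa(\chi)\leq\langle\chi\overline\chi,\tau^{2j}\rangle$. So by Lemma \ref{l:level},
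$$\kappa(\chi)\leq\pi(1)^2\leq q^{4nj}\qquad\textrm{and}\qquad\kappa(\chi)\leq q^{O((L+j)^2)}.$$
We claim that
$$\kappa(\chi)^4\leq q^{\eps n(L+j)/16}\leq(\chi(1)|S:M|)^{\eps/8}.$$
If $L\geq256j/\eps$, this follows from the first estimate. Otherwise $L+j\leq(1+256/\eps)\delta n$, and it follows from the second once $\delta$ is small.

Every $\theta\in\Irr(M)$ is a constituent of some $\chi|_M$, and $\chi|_M$ has at most $\langle\chi\pi,\chi\rangle\leq\kappa(\chi)$ constituents. For such a $\theta$, the character $\theta^S$ is contained in $\chi\pi$, so it has at most $\kappa(\chi)$ constituents counted with multiplicity. Also $\theta^S(1)\geq\max(\chi(1),|S:M|)$. By Lemma \ref{l:bound}(ii), the term of $\theta$ in (\ref{e:induced}) is at most $\kappa(\chi)^3\theta^S(1)^{-\eps/2}$. Therefore
$$\Pr(M)\leq2\sum_\chi\kappa(\chi)^4(\chi(1)|S:M|)^{-\eps/4}\leq2|S:M|^{-\eps/8}\sum_\chi\chi(1)^{-\eps/8},$$
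and Lemma \ref{l:level}(i) completes the proof.
\end{proof}

We fix this $\delta$ from now on.

\begin{lem}\label{l:parabolic}
Let $\delta n<j<(1-\delta)n$. The proportion of triples in $\cT$ that stabilize, and act irreducibly on, some totally singular $j$-space is $\lesssim q^{-\eps\delta^2n^2/2}$.
\end{lem}

\begin{proof}
The group $I$ has at most two orbits on such subspaces. Fix one subspace $Y$, and let $P$ be its stabilizer in $I$, with unipotent radical $U$. In the linear case put $Y^\perp=V$. Let $Z$ be the subgroup of $U$ acting trivially on $Y^\perp$. It is central in $U$, and $U/Z\cong\Hom(Y^\perp/Y,Y)$. When there is a form, the map $f\mapsto f-f^*$ sends $\Hom(V/Y^\perp,Y)$ onto a $P$-submodule of $Z$ of index at most $q^j$.

Let $\mathcal{U}$ be the set of triples $(x_i)\in\prod_i(C_i\cap P)$ such that $x_1x_2x_3\in U$ and $H=\langle x_1,x_2,x_3\rangle$ is irreducible on $Y$. Take a triple in $\mathcal U$. An $H$-homomorphism defined on $Y$ is determined by the image of one vector. By duality, the groups of $H$-coinvariants of $U/Z$ and of $Z$ therefore have order $q^{O(n)}$.

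Conjugate the $x_i$ by independent uniform elements $u_i\in U$. Modulo $Z$, the product changes by a uniform element of
$$\sum_ix_1\cdots x_{i-1}(1-x_i)(U/Z)=[U/Z,H].$$
If we fix the $u_i$ modulo $Z$, then in the same way the product is uniform on a coset of $[Z,H]$. So the new product is $1$ with probability at most $q^{O(n)}/|U|$. This random move preserves the uniform distribution on $\mathcal U$, and hence $|\mathcal U\cap\cT|\lesssim|\mathcal U|/|U|$.

The number of triples in $\prod_i(C_i\cap P)$ with product in $U$ is
$$\frac{|U|}{|P|}\sum_{\theta\in\Irr(P/U)}\frac{\prod_i\theta[C_i\cap P]}{\theta(1)}.$$
We sum over the $|I:P|$ images of $Y$ and use (\ref{e:count}). The required proportion is then
$$\lesssim\sum_{\theta\in\Irr(P/U)}\frac{|\theta^I(C_1)\,\theta^I(C_2)\,\theta^I(C_3)|}{\theta^I(1)}.$$
Each $\theta^I$ is contained in a character Harish-Chandra induced from a cuspidal one. So its number of constituents is at most the order of the Weyl group, which is $\lesssim1$. By Lemmas \ref{l:bound}(i) and \ref{l:standard}(ii), the sum is $\lesssim|I:P|^{-\eps}\lesssim q^{-\eps\delta^2n^2/2}$.
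\end{proof}

Call a maximal subgroup $M$ of $S$ \emph{large} if $|M|\geq q^{\eps n^2/4}$ and $M$ is neither parabolic nor covered by Lemma \ref{l:small}. We use Aschbacher's theorem, with the description of the geometric subgroups in \cite[Chapter 4]{KL}. The subgroups in the classes $\mathcal C_6$ and $\mathcal C_7$ have order $\lesssim1$. By \cite{Liebeck}, so do the maximal subgroups that are not geometric. Hence a large subgroup stabilizes one of the structures in Table \ref{ta:large}. The lower bound on $|M|$ forces $r=O(1)$, and bounds the degree of the subfield in row 4.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c|p{8.6cm}|l|}
\hline
 & Structure stabilized by $M$ & $\widetilde M$\\
\hline
1 & $V=V_1\perp V_2$, with $\dim V_1,\dim V_2>\delta n$ & $\Delta(V_1)\times\Delta(V_2)$\\
2 & $V=V_1\oplus\dots\oplus V_r$, with the $V_l$ isometric and mutually orthogonal if there is a form & $\Delta(V_1)\wr{\rm Sym}_r$\\
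3 & $V=V_1\otimes V_2$, with $2\leq r=\dim V_1\leq\dim V_2$ & ${\rm GL}(V_1)\times\Delta(V_2)$\\
4 & A subfield structure or a form: $V=V_0\otimes\F$, with $\beta(V_0)\leq\beta^{1/2}$ & $\F^*\times\Delta(V_0)$\\
5 & A field extension of prime degree $r$, or a pair of complementary totally singular subspaces for a nonzero form ($r=2$); here $\dim V_1=n/r$ and $\beta(V_1)=\beta^r$ & $\Delta(V_1)$\\
\hline
\end{tabular}
\end{center}
\caption{The large maximal subgroups}\label{ta:large}
\end{table}

In rows 1--4 put $M^\circ=M$. In row 5 let $M^\circ$ consist of the elements that are linear over the extension field, or that fix both subspaces. Then every element of $M\setminus M^\circ$ is $r$-cyclic. In each row $\widetilde M$ acts on $V$ in the natural way, and
$$|\widetilde M|\approx|M|,\qquad|S:M|\gtrsim\beta^{\delta n^2}.$$
In row 5 we even have $|S:M|\gtrsim\beta^{n^2/2}$. A similarity of $V_l$ is a scalar multiple of an element of $\Delta(V_l)$, multiplied in the orthogonal case by at most one fixed reflection. So there is a set $R$ of $O(1)$ matrices $h$, each with ${\rm rank}(h-1)=O(1)$, such that every element of $M^\circ$ acts as $yh$ for some $y\in\widetilde M$ and $h\in R$.

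\begin{lem}\label{l:table}
Each group $\widetilde M$ in Table \ref{ta:large} is controlled.
\end{lem}

\begin{proof}
The bound on $|\Irr(\widetilde M)|$ follows from Lemma \ref{l:standard}(ii). We apply Theorem \ref{t:control} to the factors $\Delta(V_l)$. The labels (ii)--(v) below refer to Lemma \ref{l:convex}.

In row 1 the parts are the products of geometric classes, and we use (ii). In row 4 a scalar only relabels the entries of $d$. By (iii) we may multiply an admissible pair by $\log\beta(V_0)/\log\beta\leq1$, and this gives the required pair. In row 5 the module $V\otimes K$ is a sum of $r$ twists of $V_1\otimes K$ by field automorphisms or duality. So a pair $(A,B)$ for $V_1$ gives the pair $(rA,rB)$ for $V$, by (ii). This is what we need, since $\beta(V_1)=\beta^r$.

In row 3 we have $|{\rm GL}(V_1)|\lesssim1$ and $\beta(V_2)=\beta$. The parts are the sets $\{y\}\times X$, with $X$ a geometric class of $\Delta(V_2)$. Let $(A,B)$ be admissible for $d(z)$, where $z\in X$, and let $\lambda_1,\dots,\lambda_r$ be the eigenvalues of $y$. By (ii) and (iii), $(A,B)$ is admissible for $d(\bigoplus_l\lambda_lz)$. The matrix $\bigoplus_l\lambda_lz$ lies in the closure of the ${\rm GL}_n(K)$-class of $y\otimes z$, so its vector majorizes $d(y\otimes z)$. Now use (v).

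In row 2 put $D=\Delta(V_1)$. A part $X$ is given by a permutation $\sigma$ and a geometric class $X_\gamma$ of $D$ for each cycle $\gamma$ of $\sigma$. It consists of the elements over $\sigma$ whose cycle products $y_\gamma$ lie in the $X_\gamma$. Let $\theta\in\Irr(\widetilde M)$ lie over $\theta_1\otimes\dots\otimes\theta_r$, so that $\theta(1)\geq\prod_l\theta_l(1)$. By \cite[\S4.3]{JK}, on the coset of $\sigma$ the character $\theta$ is a linear combination, with bounded coefficients, of $O(1)$ functions $\prod_\gamma\theta_\gamma(y_\gamma)$. In each of these, the list in which $\theta_\gamma$ is repeated $|\gamma|$ times is a rearrangement of $\theta_1,\dots,\theta_r$. If $\theta[X]\neq0$, take the function with the largest sum over $X$, and let $(A_\gamma,B_\gamma)$ be the pair for $\theta_\gamma$ and $X_\gamma$. Then
$$\frac{|\theta[X]|}{|\widetilde M|}\lesssim\prod_\gamma\frac{|\theta_\gamma[X_\gamma]|}{|D|}\lesssim\beta^{-\sum A_\gamma},\qquad\frac{\theta(1)}{|\widetilde M|}\gtrsim\beta^{-\sum|\gamma|B_\gamma}.$$
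The pair $(\sum A_\gamma,\sum|\gamma|B_\gamma)$ is admissible for $d(X)$ by (ii), (iv) and Lemma \ref{l:standard}(iv). If $\theta[X]=0$, the pair $(\|d(X)\|^2,n^2)$ serves.
\end{proof}

\begin{lem}\label{l:large}
If $M$ is large, then $\Pr(M)\lesssim\beta^{-\eps\delta n^2}$.
\end{lem}

\begin{proof}
We first count the triples of $\cT$ in $M^\circ$. Write $x_i=y_ih_i$ for $i=1,2$, with $y_i\in\widetilde M$ and $h_i\in R$, and put $y_3=(y_1y_2)^{-1}$. The map $(x_i)\mapsto(y_i)$ has fibres of size $O(1)$, and each $x_i-y_i$ has rank $O(1)$. By Lemma \ref{l:standard}(iii), $y_i$ lies in the set $D_i$ of all $y\in\widetilde M$ for which the entries of $d(y)-d_i$ are bounded by a suitable constant. For $y\in D_i$ we have $\|d(y)\|^2=\|d_i\|^2+O(n)$ and $m(y)=m_i+O(1)$. So Lemma \ref{l:table} and (\ref{e:control}) give
\begin{equation}\label{e:Di}
|\theta[D_i]|\lesssim|M|\,\beta^{-\|d_i\|^2}\big(\theta(1)|S:M|\big)^{m_i/n}\qquad(\theta\in\Irr(\widetilde M)).
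\end{equation}
By (\ref{e:frob}) and (\ref{e:slack}), the number of triples is $\lesssim|M|^2\beta^{-\sum\|d_i\|^2}|S:M|^{1-\eps}$. We multiply by $|S:M|$ and divide by (\ref{e:count}). These triples contribute $\lesssim|S:M|^{-\eps}\lesssim\beta^{-\eps\delta n^2}$ to $\Pr(M)$.

Now suppose that some triple of $\cT$ lies in $M$ but not in $M^\circ$. Then we are in row 5, and at least two entries lie outside $M^\circ$. After a cyclic permutation, $g_1$ and $g_2$ are $r$-cyclic. By $(*)$, every $r$-cyclic $g_i$ has $\|d_i\|^2\leq\eps n^2/10$. There are at most $|M||C_3\cap M|$ triples of $\cT$ in $M$, so by (\ref{e:count})
$$\Pr(M)\lesssim\beta^{\|d_1\|^2+\|d_2\|^2}\frac{|C_3\cap M|}{|C_3|}\leq\beta^{\eps n^2/5}\frac{|C_3\cap M|}{|C_3|}.$$
If $g_3$ is $r$-cyclic, the last fraction is at most $|M|/|C_3|\lesssim\beta^{-n^2/2+\eps n^2/10}$. If not, then $C_3\cap M\subseteq M^\circ$. In that case (\ref{e:Di}) with $\theta=1$ shows that the fraction is $\lesssim|S:M|^{m_3/n-1}\lesssim\beta^{-\eps n^2/2}$. In both cases $\Pr(M)\lesssim\beta^{-\eps n^2/5}$.
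\end{proof}

\noindent\textit{Proof of Proposition \ref{p:provided}.}
A triple in $\cT$ that does not generate $S$ lies in a maximal subgroup $M$. For each $j$, Lemma \ref{l:small} concerns $O(1)$ classes of subgroups, so these subgroups account for a proportion $O(q^{-\eps n/16})$ in total. If $M$ is parabolic, the triple has a minimal nonzero invariant totally singular subspace, and Lemma \ref{l:small} or Lemma \ref{l:parabolic} applies to that subspace. If $M$ is large, Lemma \ref{l:large} applies. In the remaining case $|M|<q^{\eps n^2/4}$, and by (\ref{e:slack}) and (\ref{e:count})
$$\Pr(M)\leq\frac{|S:M||M|^2}{|\cT|}\lesssim|M|\,\beta^{-\eps n^2}\leq q^{-\eps n^2/4}.$$
By \cite[\S6]{GLT0}, the number of classes of maximal subgroups of $S$ is $O(n^6+n\log q)$, which is $\lesssim1$. So for large $n$ the proportion of triples that do not generate is at most $q^{-\eps n/20}$. $\square$

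\section{Character sums over geometric classes}\label{s:char}

In this section we prove Theorem \ref{t:control}. We write $\chi[X]$ as a sum over the Weyl group of a function attached to $\chi$ times a function attached to $X$. If $\chi(1)$ is small, the first function is built from vectors fixed by many reflections. If $X$ is small, the second is built from vectors negated by many reflections. The two can be paired only through polynomials of high degree, and each degree saves a factor of $q$.\\

Let $T$ be an $F$-stable maximal torus of $G$, with root system $\Phi$ and Weyl group $W$. Note that $|W|\lesssim1$. Let $\Lambda$ be the set of the $n$ weights of $T$ on $V\otimes K$. In the symplectic and orthogonal cases the form pairs each weight with an \emph{opposite} weight, and we consider only partitions of $\Lambda$ that are preserved by this involution. The zero weight, when present, is its own opposite.

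For a partition $\cP$ of $\Lambda$, let $\|\cP\|^2$ be the sum of the squares of the sizes of its parts. Let $\Phi(\cP)$ be the set of roots $\omega-\omega'$, where $\omega,\omega'$ are distinct, nonzero, nonopposite weights in the same part. Each such root arises from exactly $1/e$ ordered pairs of weights. So, if $\cP\wedge\cQ$ denotes the common refinement,
\begin{equation}\label{e:roots}
|\Phi(\cP)|=e\|\cP\|^2+O(n),\qquad\Phi(\cP)\cap\Phi(\cQ)=\Phi(\cP\wedge\cQ).
\end{equation}

The reflection group of a root subsystem $\Psi\subseteq\Phi$ is a product of factors acting on disjoint sets of weights. A factor is either ${\rm Sym}_k$, permuting $k$ weights and their opposites, or of type $B_k$ or $D_k$, acting on $k$ opposite pairs. An irreducible representation $E$ of the product is labelled by a partition $\mu$ for each factor ${\rm Sym}_k$, and by a pair of partitions $(\xi,\eta)$ for each other factor. In type $D_k$ this means a constituent of the restriction from type $B_k$. The labels $(k)$ and $((k),\emptyset)$ denote trivial representations.

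We attach to $E$ a partition $\cP(E)$ of $\Lambda$. For a factor ${\rm Sym}_k$ take parts of sizes $\mu_i$, together with their opposites. For the other factors take self-opposite parts of sizes $2\xi_i$ and $2\eta_i$. The zero weight may stand alone or join any self-opposite part. Then $\Phi(\cP(E))\subseteq\Psi$. As usual, $b(E)$ denotes the least degree in which $E$ occurs in the symmetric algebra of the reflection representation.

\begin{lem}\label{l:weyl}
The reflections in the roots of $\Phi(\cP(E))$ have a common nonzero fixed vector in $E$, and $b(E\otimes\sgn)\leq\frac12|\Phi(\cP(E))|+O(n)$.
\end{lem}

\begin{proof}
For ${\rm Sym}_k$, the representation $\mu$ has a vector fixed by the Young subgroup of type $\mu$, and $b(E\otimes\sgn)=\sum_i\binom{\mu_i}2$. In type $B_k$, the representation $(\xi,\eta)$ is induced from $\xi\otimes\eta$, twisted by a linear character that is trivial on the subgroups of types $D_{\xi_i}$ and $D_{\eta_i}$. So the product of these subgroups fixes a vector. Here
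$$b(E\otimes\sgn)=\sum_i\xi_i(\xi_i-1)+\sum_i\eta_i(\eta_i-1)+|\xi|.$$
Restriction to type $D_k$ does not increase $b$. If the restriction splits, the two halves are exchanged by a sign change. This normalizes the product above, so both halves have a fixed vector.
\end{proof}

Fix $\chi\in\Irr(\Delta)$ and a geometric class $X=\mathbf X^F$, where $\mathbf X$ is a class of $G$, and put $d=d(X)$. We use Deligne--Lusztig theory as presented in \cite{DM,GM}. For $w\in W$, the characters $\theta_{w,s}$ of $T^{wF}$ correspond to the elements $s$ of the dual torus fixed by the dual of $wF$. Let $R_w(s)$ be the Deligne--Lusztig character, and put
$$f(w,s)=\langle\chi,R_w(s)\rangle.$$
For $t\in T^{wF}$ let $H_t=C_G(t)^\circ$, and let $O_t$ be the set of unipotent $u\in H_t$ with $tu\in\mathbf X$. Let $h(w,t)$ be the inner product, on $H_t^{wF}$, of the Green function of $T$ with the characteristic function of $O_t^{wF}$.

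By Geck's theorem \cite[Appendix]{Geck1}, the characteristic function of the rational points of an $F$-stable class of a connected reductive group is a linear combination of Deligne--Lusztig characters. We apply this to $X$. The formula for the projection on the span of these characters, together with the character formula \cite[Chapter 12]{DM}, gives
\begin{equation}\label{e:expand}
\frac{\chi[X]}{|\Delta|}=\frac1{|W|}\sum_{w,s,t}\theta_{w,s}(t)\,f(w,s)\,h(w,t).
\end{equation}
The elements $s$ in the nonzero terms lie in a single $W$-orbit, and so do the elements $t$. Put $\Phi_s=\{\alpha\in\Phi:\alpha^\vee(s)=1\}$ and $\Phi_t=\{\alpha\in\Phi:\alpha(t)=1\}$, and let $W_s$ and $W_t$ be their reflection groups. In the next two lemmas, $wF$ fixes $s$ and $t$.

\begin{lem}\label{l:f}
The function $v\mapsto f(vw,s)$ on $W_s$ is $\lesssim1$ in absolute value. It is a linear combination of matrix coefficients of representations $E\in\Irr(W_s)$ that satisfy
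$$\chi(1)\gtrsim\beta^{(n^2-\|\cP(E)\|^2)/2}.$$
\end{lem}

\begin{proof}
The first claim holds because $\langle R_w(s),R_w(s)\rangle\leq|W|$. Suppose that the function is nonzero. Since $G$ has connected centre, we can apply Lusztig's classification \cite[4.23, 4.26]{Lusztig}; see also \cite[Chapter 4]{GM}. It attaches to $\chi$ a unipotent character $\psi$ of the centralizer of $s$ in the dual group, and a family $\mathcal F\subseteq\Irr(W_s)$. Our function is a linear combination of twisted characters of members of $\mathcal F$, and $\chi(1)\approx q^{(|\Phi|-|\Phi_s|)/2}\psi(1)$.

For $E\in\mathcal F$, the polynomial in $q$ that gives $\psi(1)$ has degree $|\Phi_s|/2-a(E\otimes\sgn)$. Here $a$ is Lusztig's invariant, which satisfies $a\leq b$. This polynomial is $2^{-O(n)}$ times a product of a power of $q$ and $O(n\log n)$ cyclotomic polynomials. The value at $q$ of a cyclotomic polynomial of degree $k$ is at least $q^k/4$. Hence $\chi(1)\gtrsim q^{|\Phi|/2-b(E\otimes\sgn)}$. Now use $|\Phi|=en^2+O(n)$, Lemma \ref{l:weyl} and (\ref{e:roots}).
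\end{proof}

\begin{lem}\label{l:h}
For $v\in W_t$ put $\gamma(v)=|T^{vwF}|\,h(vw,t)$. Then $|\gamma(v)|\lesssim\beta^{-\|d\|^2/2}$. Moreover $\gamma$ is a linear combination of matrix coefficients of representations $\varphi\in\Irr(W_t)$ for which the sizes of the parts of $\cP(\varphi\otimes\sgn)$ majorize $d$.
\end{lem}

Here we factorize $W_t$ according to the eigenspaces of $t$, and the zero weight joins a largest part in its eigenspace.

\begin{proof}
We may assume that $O_t$ is nonempty. It is a union of at most $|W|$ unipotent classes of $H=H_t$, and $d(tu)=d$ for all $u\in O_t$. By Lemma \ref{l:standard}, the characteristic function of $O_t^{vwF}$ has squared norm $\lesssim\beta^{-\|d\|^2}$. A Green function has squared norm at most $|W|$, and $|T^{vwF}|\lesssim1$. So the first claim follows from the Cauchy--Schwarz inequality.

We give $H$ the Frobenius endomorphism $wF$. Let $Q_v$, for $v\in W_t$, be its Green functions, so that $h(vw,t)=\langle Q_v,1_{O_t}\rangle$. For a Frobenius-stable $\varphi\in\Irr(W_t)$, choose a real twisted character $\widetilde\varphi$ and put $Q_\varphi=|W_t|^{-1}\sum_v\widetilde\varphi(v)Q_v$. The orthogonality relations give $\langle Q_v,Q_\varphi\rangle=\widetilde\varphi(v)/|T^{vwF}|$. Let $O_\varphi$ be the unipotent class attached to $\varphi$ by the Springer correspondence. By theorems of Lusztig and Shoji, valid for every $q$ (see \cite[\S2]{Geck2}), the following hold.
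\begin{enumerate}[(a)]
\item $Q_\varphi$ vanishes outside the closure of $O_\varphi$.
\item For each class $O$, the $Q_\varphi$ with $O_\varphi=O$ have linearly independent restrictions to $O$.
\end{enumerate}

Let $O\subseteq O_t$ be a Frobenius-stable class. By Geck's theorem, $1_O$ is a linear combination of the $Q_\varphi$. By (a) and (b), any class that is maximal among the $O_\varphi$ occurring must be $O$ itself. Thus $\gamma$ is a linear combination of functions $\widetilde\varphi$ such that $O_\varphi$ lies in the closure of the class of some $u\in O_t$.

It remains to prove majorization for such a $\varphi$. We work on one eigenspace of $t$ at a time, and write $\mu'$ for the conjugate of a partition $\mu$. The corresponding piece of $d$ is the conjugate of the Jordan type of $u$ on that eigenspace.

For a factor ${\rm GL}_k$ of $H$, the class $O_\varphi$ has Jordan type the label $\mu$ of $\varphi$. This is dominated by the type of $u$. So $\mu'$, which is the label of $\varphi\otimes\sgn$, dominates the corresponding piece of $d$.

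For a symplectic or orthogonal factor of rank $k$, let $\varphi$ have label $(\xi,\eta)$ and put $\mu=\xi+\eta$. By the Littlewood--Richardson rule, $\mu$ occurs in the restriction of $\varphi$ to the Weyl group ${\rm Sym}_k$ of some Levi subgroup $L={\rm GL}_k$. Let $z\in L$ be unipotent of type $\mu$. We claim that $z$ lies in the closure of $O_\varphi$.

The claim does not involve the rational structure, so we may take the factor to be split and $z$ to be rational. The Harish-Chandra restriction of $Q_\varphi$ to $L$ is $\sum_\rho\langle\varphi|_{{\rm Sym}_k},\rho\rangle Q^L_\rho$. The values of the $Q^L_\rho$ are modified Kostka--Foulkes polynomials in $q$. They are nonnegative, and $Q^L_\mu(z)>0$. So $Q_\varphi$ is nonzero at some element of $zU$, where $U$ is the unipotent radical of the parabolic subgroup. The closure of the class of that element contains $z$, and the claim follows from (a).

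On the eigenspace, $z$ has type $\mu\cup\mu$, with one more block of size $1$ if the dimension is odd. This type is dominated by that of $u$. So $2\mu'$, with $1$ added to the first part in odd dimension, dominates the corresponding piece of $d$. Finally, $\mu'=\xi'\cup\eta'$ and $\varphi\otimes\sgn$ has label $(\eta',\xi')$. So these numbers are exactly the sizes of the parts of $\cP(\varphi\otimes\sgn)$ in the eigenspace.
\end{proof}

\noindent\textit{Proof of Theorem \ref{t:control}.}
The numbers of characters and of geometric classes are $\lesssim1$ by Lemma \ref{l:standard}(ii). If $\chi[X]=0$, the pair $(\|d\|^2,n^2)$ serves. So assume that $\chi[X]\neq0$.

Fix $s$ and $t$ in (\ref{e:expand}), and let $W_0$ be the reflection group of $\Phi_s\cap\Phi_t$. The elements $w$ for which $wF$ fixes both $s$ and $t$ form a union of cosets $W_0w$. We claim that $\theta_{w,s}(t)$ is constant on each coset. Lift $s$ to a vector $\tilde s$ in the rational span of the character lattice of $T$, and $t$ to a vector $\tilde t$ in the rational span of the cocharacter lattice. With the usual identifications,
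$$\theta_{w,s}(t)=\exp\big(2\pi\sqrt{-1}\,\langle\tilde s,(wF-1)\tilde t\rangle\big).$$
Multiplying $w$ on the left by the reflection in $\alpha\in\Phi_s\cap\Phi_t$ changes the pairing by $-\langle\tilde s,\alpha^\vee\rangle\langle\alpha,wF\tilde t\rangle$. This is a product of two integers, which proves the claim.

There are $\lesssim1$ choices for $s$, $t$ and the coset. So for one of them we have $|\chi[X]|/|\Delta|\lesssim|\Sigma|$, where
$$\Sigma=\sum_{v\in W_0}\frac{f(vw,s)\,\gamma(v)}{|T^{vwF}|}.$$
Let $\mathcal S^k$ be the $k$-th symmetric power of the complexified cocharacter lattice of $T$. On that lattice $F=qF_0$, with $F_0$ of finite order. Since $|T^{vwF}|=\det(q-vwF_0)$, we get
\begin{equation}\label{e:molien}
\Sigma=q^{-\dim T}\sum_{k\geq0}q^{-k}\sum_{v\in W_0}f(vw,s)\,\gamma(v)\,{\rm tr}(vwF_0,\mathcal S^k).
\end{equation}

Let $E$ and $\varphi$ range over the representations in Lemmas \ref{l:f} and \ref{l:h}. Let $\cP$ range over the $W_s$-translates of $\cP(E)$, and $\cQ$ over the $W_t$-translates of $\cP(\varphi\otimes\sgn)$. Choose $\cP$ and $\cQ$ so that $k_0=\frac12|\Phi(\cP\wedge\cQ)|$ is minimal. We show that the inner sum in (\ref{e:molien}) vanishes for $k<k_0$.

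If that sum is nonzero, then some $E\otimes\varphi\otimes\mathcal S^k$ has a nonzero $W_0$-fixed vector. Since $E$ and $\varphi$ are self-dual, there is then a nonzero $W_0$-map $E\otimes\varphi\to\mathcal S^k$. By Lemma \ref{l:weyl}, $E$ is spanned by vectors $x$, each fixed by the reflections in $\Phi(\cP_1)$ for some translate $\cP_1$. Likewise $\varphi$ is spanned by vectors $y$, each negated by the reflections in $\Phi(\cQ_1)$ for some translate $\cQ_1$. Some $x\otimes y$ has nonzero image in $\mathcal S^k$. The reflections in $\Phi(\cP_1)\cap\Phi(\cQ_1)$ lie in $W_0$ and negate this polynomial. It is therefore divisible by the product of the corresponding positive coroots. By (\ref{e:roots}), this gives $k\geq k_0$.

Put $\ell=\dim T$. For $j\geq0$ we have $\dim\mathcal S^{k_0+j}\leq\binom{k_0+\ell}{\ell}\binom{j+\ell}{\ell}$. Since $k_0\leq n^2$ and $q\geq2$, it follows that $\sum_{k\geq k_0}q^{-k}\dim\mathcal S^k\lesssim q^{-k_0}$. So (\ref{e:molien}), (\ref{e:roots}) and Lemmas \ref{l:f} and \ref{l:h} give
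$$\frac{|\chi[X]|}{|\Delta|}\lesssim\beta^{-(\|d\|^2+\|\cP\wedge\cQ\|^2)/2},\qquad\frac{\chi(1)}{|\Delta|}\gtrsim\beta^{-(n^2+\|\cP\|^2)/2}.$$

It remains to check that this pair of exponents is admissible. Let $P_j$ and $Q_i$ be the parts of $\cP$ and $\cQ$, and put $v_i=(|Q_i\cap P_j|)_j$. Then
$$\|v_i\|\leq|Q_i|,\qquad\sum_i\|v_i\|^2=\|\cP\wedge\cQ\|^2,\qquad\Big\|\sum_iv_i\Big\|^2=\|\cP\|^2.$$
So $(\|\cP\wedge\cQ\|^2,\|\cP\|^2)$ is admissible for the vector $(|Q_i|)$. By Lemmas \ref{l:h} and \ref{l:convex}(v), it is admissible for $d$. By Lemma \ref{l:convex}(iii), so is its average with $(\|d\|^2,n^2)$. This proves Theorem \ref{t:control}. By Propositions \ref{p:provided} and \ref{p:reduction}, Theorems \ref{t:orders} and \ref{t:classes} and both corollaries follow. $\square$

\end{document}
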